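\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ten}{\otimes}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{rem}[lemma]{Remark}
\newtheorem*{question*}{Question}

\begin{document}
\title{The lifting property under twisting and measure equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
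We prove that the lifting property of the full $C^*$-algebra of a countable group is invariant under measure equivalence and under twisting by a $2$-cocycle. The second statement answers a question of Fournier-Facio and Willett for the lifting property. For the local lifting property we answer their question under a Connes embeddability assumption. As an application, the lifting property fails for every wreath product of a nontrivial group by a nonamenable group.
\end{abstract}
\maketitle

\section{Introduction}
The commutation relation
\[uv=e^{2\pi i\theta}vu\]
describes the projective representations of $\Z^2$, and it has an analog for every discrete group $\Gamma$. Given a normalized $2$-cocycle $\si:\Gamma\times\Gamma\to\T$, a \emph{$\si$-representation} is a family of unitaries satisfying
\[u_gu_h=\si(g,h)u_{gh},\qquad g,h\in\Gamma.\]
The twisted group $C^*$-algebra $C^*(\Gamma,\si)$ is the universal $C^*$-algebra generated by such a family. For $\Gamma=\Z^d$ these are the noncommutative tori, whose perturbations were studied by Haagerup and R{\o}rdam \cite{HR} and by Gao \cite{Gao}. A basic tool there is that cocycles multiply under tensor products. Gao uses it to assemble $d$-tori from $2$-tori. He also uses it, following \cite{HR}, to show that the perturbation distance between tori is translation invariant. Thus a perturbation problem at one cocycle can be carried to any other cocycle.

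We apply this idea to lifting problems. A unital $C^*$-algebra $A$ has the \emph{lifting property} (LP) if every unital completely positive (ucp) map from $A$ to a quotient $B/J$ of a unital $C^*$-algebra has a ucp lift to $B$. It has the \emph{local lifting property} (LLP) if such lifts exist on every finite dimensional operator system in $A$ (see \cite{Ki93,Oz04}). The full algebra $C^*(\Gamma)$ has the LP for countable amenable groups \cite{CE} and countable free groups \cite{Ki94}. Fournier-Facio and Willett \cite{FFW} added many examples, including $3$-manifold groups, limit groups and virtually free-by-cyclic groups. On the other hand, the LLP fails for $\Z^2\rtimes SL_2(\Z)$ \cite{ISW}, and it was recently shown to fail for $\F_2\times\F_2$ \cite{Io26,Ro26,Ma}.

Both properties pass to subgroups and, for countable groups, to extensions with amenable quotient (see \cite{FFW}). Central extensions are treated in \cite{FFW} in special cases, and this led to the following problem, which is Question 1.12 there.
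\begin{question*}[Fournier-Facio--Willett]
If $C^*(\Gamma)$ has the LP, or the LLP, does $C^*(\Gamma,\si)$ have the same property for every $2$-cocycle $\si$?
\end{question*}

\begin{theorem}\label{twist}
Let $\Gamma$ be a discrete group and $\si$ a normalized $2$-cocycle.
\begin{enumerate}
\item[i)] $C^*(\Gamma,\si)$ has the LP if and only if $C^*(\Gamma)$ has the LP.
\item[ii)] Suppose $\Gamma$ is countable and has a $\si$-representation in a Connes embeddable tracial von Neumann algebra. Then $C^*(\Gamma,\si)$ has the LLP if and only if $C^*(\Gamma)$ has the LLP.
\end{enumerate}
\end{theorem}
Part i) settles the question for the LP. For the LLP the answer is partial, since we do not know whether the assumption in ii) can be dropped.

The construction behind i) is explicit. Let $\phi:C^*(\Gamma,\si)\to B/J$ be ucp, and let $z$ be the regular $\bar\si$-representation. The function $g\mapsto\phi(u_g)\ten z_g$ is untwisted, so it has a positive definite lift $\Psi$. Then
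\begin{equation}\label{idea}
f(g)=(\id\ten\tr)\big(\Psi(g)(1\ten z_g)^*\big)
\end{equation}
defines a lift of $\phi$. The first step is the translation used in \cite{HR,Gao}. The second step translates back and removes the added tensor factor at the same time.

The construction also works for cocycles that take values in another group. This links groups which may have no algebraic relation to each other. A \emph{coupling} of two countable groups $\Gamma$ and $\Lambda$ is a nonzero standard $\si$-finite measure space $(\Omega,m)$ with commuting, free, measure preserving actions of $\Gamma$ and $\Lambda$, each having a Borel fundamental domain. We call $\Lambda$ a \emph{measure equivalence subgroup} of $\Gamma$ if there is a coupling in which the fundamental domain of $\Gamma$ has finite measure. The groups are \emph{measure equivalent} if both domains can be taken of finite measure (see the survey \cite{Fu}). Our main theorem is the following.
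\begin{theorem}\label{main}
Let $\Lambda$ be a measure equivalence subgroup of a countable group $\Gamma$. If $C^*(\Gamma,\si)$ has the LP for some cocycle $\si$, then $C^*(\Lambda,\si')$ has the LP for every cocycle $\si'$. In particular, the LP of the full group $C^*$-algebra is a measure equivalence invariant.
\end{theorem}
To our knowledge this was not known even for two lattices in the same locally compact group. It shows that all treeable groups have the LP. It also allows a counterexample involving $\F_2$ to be transported to groups that have no free subgroups. Write $\Sigma\wr\Gamma=(\bigoplus_\Gamma\Sigma)\rtimes\Gamma$.
\begin{theorem}\label{wreath}
Let $\Sigma$ be a nontrivial countable group and $\Gamma$ a nonamenable countable group. Then $C^*(\Sigma\wr\Gamma)$ does not have the LP. If $\Gamma$ contains $\F_2$, it does not have the LLP.
\end{theorem}
For example, the abelian-by-free group $(\Z/2)\wr\F_2$ fails the LLP although it does not contain $\F_2\times\F_2$.

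Several ingredients come from earlier work. Taking diagonal coefficients as in \eqref{idea} is Haagerup's device for turning maps on a group algebra into multipliers \cite{Ha}. Ioana, Spaas and Wiersma \cite{ISW} used lifts into twisted group algebras to obtain obstructions to the LP. Inducing functions through a coupling is the usual way to transfer approximation properties (see \cite{CZ}). What we add is the transfer of an exact lift. In Theorem \ref{wreath}, the use of an expander to pack many unitaries into a few generators follows Ioana \cite{Io21}, and the passage from $\F_2$ to a nonamenable group follows Monod and Ozawa \cite{MO}.

Section 2 treats scalar cocycles and central extensions. Section 3 extends the argument to couplings and proves Theorem \ref{main}. Wreath products are the subject of Section 4. The Appendix states the lifting theorems that we quote.

\section{Lifting for twisted group $C^*$-algebras}
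Let $B$ be a unital $C^*$-algebra. A kernel $k:S\times S\to B$ is \emph{positive definite} if the matrix $[k(s_i,s_j)]_{i,j}$ is positive for all $s_1,\dots,s_n\in S$. A $\si$-representation satisfies
\begin{equation}\label{star}
u_g^*u_h=\overline{\si(g,g^{-1}h)}\,u_{g^{-1}h}.
\end{equation}
Accordingly, we call $f:\Gamma\to B$ \emph{$\si$-positive definite} if the kernel
\[(g,h)\mapsto\overline{\si(g,g^{-1}h)}\,f(g^{-1}h)\]
is positive definite. Such functions with $f(e)=1$ are the same thing as ucp maps $C^*(\Gamma,\si)\to B$, through $f(g)=\phi(u_g)$ (Lemma \ref{naimark}). Both parts of Theorem \ref{twist} follow from one lemma.

\begin{lemma}\label{transfer}
Let $\si,\si'$ be cocycles on $\Gamma$. Let $B\subset D$ be a unital inclusion of $C^*$-algebras, with closed ideals $J\subset B$ and $I\subset D$ such that $J\subset I$. Suppose we are given
\begin{enumerate}
\item[i)] a $\si'\bar\si$-representation $z$ in $D$ that commutes with $B$;
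\item[ii)] a conditional expectation $E:D\to B$ with $E(I)\subset J$ and $E(z_gd)=E(dz_g)$ for all $g\in\Gamma$, $d\in D$.
\end{enumerate}
If every ucp map $C^*(\Gamma,\si')\to D/I$ has a ucp lift, then so does every ucp map $C^*(\Gamma,\si)\to B/J$.
\end{lemma}
\begin{proof}
Let $\phi:\Gamma\to B/J$ be $\si$-positive definite with $\phi(e)=1$. Choose $b_g\in B$ representing $\phi(g)$. By \eqref{star} applied to $z$,
\[\overline{\si'(g,g^{-1}h)}\,b_{g^{-1}h}z_{g^{-1}h}=z_g^*\Big(\overline{\si(g,g^{-1}h)}\,b_{g^{-1}h}\Big)z_h.\]
Since $J\subset I$, the right side is a positive definite kernel modulo $I$. Hence $g\mapsto b_gz_g+I$ is $\si'$-positive definite. By assumption there is a $\si'$-positive definite function $\Psi:\Gamma\to D$ with $\Psi(e)=1$ and $\Psi(g)-b_gz_g\in I$. Set
\[f(g)=E(\Psi(g)z_g^*).\]
Then $f(e)=1$, and
\[f(g)-b_g=E\big((\Psi(g)-b_gz_g)z_g^*\big)\in J.\]

It remains to check positivity. By \eqref{star} we have $z_h^*z_g=(\si'\bar\si)(g,g^{-1}h)\,z_{g^{-1}h}^*$. Using ii),
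\begin{align*}
E\Big(z_g\,\overline{\si'(g,g^{-1}h)}\,\Psi(g^{-1}h)\,z_h^*\Big)
&=\overline{\si'(g,g^{-1}h)}\,E\big(\Psi(g^{-1}h)z_h^*z_g\big)\\
&=\overline{\si(g,g^{-1}h)}\,f(g^{-1}h).
\end{align*}
The left side is a positive definite kernel because $E$ is completely positive. So $f$ is a $\si$-positive definite lift of $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twist}]
For i), suppose $C^*(\Gamma,\si')$ has the LP, and let $B/J$ be any quotient. Let $N=C_r^*(\Gamma,\si'\bar\si)$, with its canonical unitaries $z_g$ and its canonical trace $\tr$. Lemma \ref{transfer} applies to
\[D=B\ten_{\min}N,\qquad I=J\ten_{\min}N,\qquad E=\id\ten\tr.\]
Hence $C^*(\Gamma,\si)$ has the LP. Since $\si$ and $\si'$ are arbitrary, this gives both directions.

For ii), note that a $\si$-representation in $N$ gives a $\bar\si$-representation in the complex conjugate algebra, which is again Connes embeddable. So it suffices to prove the following. If $C^*(\Gamma,\si')$ has the LLP, and $z$ is a $\si'\bar\si$-representation in a Connes embeddable algebra $(N,\tr)$, then $C^*(\Gamma,\si)$ has the LLP.

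Take $B=B(\ell_2)$ and let $J$ be the compact operators. Put $D=B(\ell_2)\bar\ten N$ and $E=\id\ten\tr$. Let $I$ be the norm closure of the two-sided ideal
\[I_0=\{x\in D:(\Tr\ten\tr)(x^*x)<\infty\}.\]
Then $J\ten1\subset I$. For $x\in I_0$ the operator $E(x^*x)$ is of trace class, and $E(x)^*E(x)\le E(x^*x)$. Thus $E(I)\subset J$.

The algebra $D$ is QWEP, so every ucp map $C^*(\Gamma,\si')\to D/I$ lifts, by Theorem \ref{known} iii). By Lemma \ref{transfer}, every ucp map from $C^*(\Gamma,\si)$ to the Calkin algebra lifts. Theorem \ref{known} iv) now gives the LLP.
\end{proof}

The reduction of central extensions to twisted algebras is taken from \cite{FFW}. With Theorem \ref{twist} it gives a statement with no further assumptions.
\begin{cor}
If $C^*(\Gamma)$ has the LP, then so does $C^*(\tilde\Gamma)$ for every countable central extension $\tilde\Gamma$ of $\Gamma$.
\end{cor}
\begin{proof}
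Let $Z$ be the central kernel. For a character $\chi$ of $Z$, the quotient $A_\chi$ of $A=C^*(\tilde\Gamma)$ in which $Z$ acts by $\chi$ is a twisted group $C^*$-algebra of $\Gamma$. So $A_\chi$ has the LP. For any $C^*$-algebra $D$, the group $Z$ acts by a character in each irreducible representation of $A\ten_{\max}D$. Hence $\|x\|=\sup_\chi\|x^\chi\|$, where $x^\chi$ is the image of $x$ in $A_\chi\ten_{\max}D$.

Now let $x\in A\ten_{\max}\prod_iD_i$, with images $x_i\in A\ten_{\max}D_i$. Applying Theorem \ref{known} v) to each $A_\chi$ gives
\[\|x\|=\sup_\chi\|x^\chi\|=\sup_\chi\sup_i\|x_i^\chi\|=\sup_i\|x_i\|.\]
By the same theorem, $A$ has the LP.
\end{proof}

\section{Lifting for measure equivalent groups}
We now replace the tensor product of Section 2 by a crossed product. The next proposition says that the LP is automatically equivariant. The positivity in its conclusion is the one introduced for group actions by Anantharaman-Delaroche \cite{AD}.

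\begin{prop}\label{equiv}
Suppose $C^*(\Gamma)$ has the LP. Let $\Gamma$ act on unital $C^*$-algebras $\B$ and $\A$, with both actions denoted by $\al$. Let $q:\B\to\A$ be an equivariant unital $*$-homomorphism, and let $c_g\in q(\B)$ be unitaries with $c_{gg'}=c_g\al_g(c_{g'})$. Then there exist contractions $f_g\in\B$ such that
\begin{enumerate}
\item[i)] $f_e=1$ and $q(f_g)=c_g$ for all $g\in\Gamma$;
\item[ii)] the kernel $(g,g')\mapsto\al_g(f_{g^{-1}g'})$ is positive definite.
\end{enumerate}
\end{prop}
\begin{proof}
In both reduced crossed products, write $z_g$ for the canonical unitaries and $E$ for the canonical conditional expectation. The map $q$ induces a $*$-homomorphism
\[q_*:\B\rtimes_r\Gamma\to\A\rtimes_r\Gamma,\qquad E\circ q_*=q\circ E.\]
By the cocycle identity, $g\mapsto c_gz_g$ is a unitary representation of $\Gamma$. It lies in the range of $q_*$, which is a quotient of $\B\rtimes_r\Gamma$. The LP therefore gives a ucp map $\Psi:C^*(\Gamma)\to\B\rtimes_r\Gamma$ with $q_*\Psi(u_g)=c_gz_g$.

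Set $f_g=E(\Psi(u_g)z_g^*)$. These are contractions, and i) holds. Since $E(z_gdz_g^*)=\al_g(E(d))$, we have
\[\al_g(f_{g^{-1}g'})=E\big(z_g\Psi(u_g^*u_{g'})z_{g'}^*\big).\]
This proves ii), because $\Psi$ and $E$ are completely positive.
\end{proof}

Fix a coupling $(\Omega,m)$ of $\Gamma$ and $\Lambda$. After removing an invariant null set, we may assume that both actions are free everywhere and that each fundamental domain meets each orbit of its group exactly once. Let $X$ be the fundamental domain of $\Lambda$ and $Y$ that of $\Gamma$. Define the Borel map $\ell:\Omega\to\Lambda$ by $\om\in\ell(\om)X$. It satisfies
\begin{equation}\label{ell}
\ell(h\om)=h\,\ell(\om),\qquad h\in\Lambda.
\end{equation}
For $h\in\Lambda$ and $y\in Y$, let $h\cdot y$ be the unique point of $Y\cap\Gamma hy$. This defines a measure preserving action of $\Lambda$ on $Y$.

Let $v_h$ be the canonical unitaries of $A=C^*(\Lambda)$. Let $B$ be the full $C^*$-algebra of the free group on symbols $w_h$, $h\in\Lambda$. Define the surjection $q:B\to A$ by $q(w_h)=v_h$. Our aim is a ucp section of $q$. We first lift along the orbits of $\Gamma$.

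\begin{lemma}\label{kernel}
Suppose $C^*(\Gamma)$ has the LP. There is a Borel function $k$, defined on pairs of points of $\Omega$ in the same $\Gamma$-orbit and taking values in the unit ball of $B$, such that
\begin{enumerate}
\item[i)] $k$ is positive definite on each $\Gamma$-orbit, and $k(\om,\om)=1$;
\item[ii)] $k(h\om,h\om')=k(\om,\om')$ for all $h\in\Lambda$;
\item[iii)] $q(k(\om,\om'))=v_{\ell(\om)}^*v_{\ell(\om')}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\B$ and $\A$ be the algebras of bounded $\Lambda$-invariant Borel functions on $\Omega$ with values in $B$ and $A$, respectively. Since $B$ and $A$ are separable, these are $C^*$-algebras under the supremum norm. The group $\Gamma$ acts on both by $\al_g(b)(\om)=b(g^{-1}\om)$. Composition with $q$ is an equivariant $*$-homomorphism $\B\to\A$. Define
\[c_g(\om)=v_{\ell(\om)^{-1}\ell(g^{-1}\om)}.\]
This function is $\Lambda$-invariant by \eqref{ell}, and $c_{gg'}=c_g\al_g(c_{g'})$. Replacing $v$ by $w$ in the formula gives a preimage of $c_g$ in $\B$.

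Let $f_g\in\B$ be given by Proposition \ref{equiv}, and put
\[k(\om,g^{-1}\om)=f_g(\om).\]
This is well defined because $\Gamma$ acts freely. Property i) follows from $f_e=1$ and
\[k(g^{-1}\om,g'^{-1}\om)=\al_g(f_{g^{-1}g'})(\om).\]
Property ii) holds because $f_g$ is $\Lambda$-invariant and the two actions commute. Property iii) is the identity $q(f_g)=c_g$.
\end{proof}

Next we return to $\Lambda$. The argument needs less than finiteness of $m(Y)$.
\begin{theorem}\label{coupling}
Suppose the representation of $\Lambda$ on $L_2(Y,m)$ has almost invariant unit vectors. If $C^*(\Gamma)$ has the LP, then $C^*(\Lambda)$ has the LP.
\end{theorem}
\begin{proof}
For $y\in Y$ and $h\in\Lambda$, set $s_h(y)=h(h^{-1}\cdot y)$. This point lies in the $\Gamma$-orbit of $y$, and by \eqref{ell},
\[\ell(s_h(y))=h\,\ell(h^{-1}\cdot y).\]
Write $W(y)=w_{\ell(y)}$. With $k$ from Lemma \ref{kernel}, define
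\[F_h(y)=W(y)\,k(y,s_h(y))\,W(h^{-1}\cdot y)^*.\]
Each $F_h$ is a Borel function from $Y$ to the unit ball of $B$, and $F_e=1$. By Lemma \ref{kernel} iii),
\begin{equation}\label{lifts}
q(F_h(y))=v_{\ell(y)}\,v_{\ell(y)}^*\,v_hv_{\ell(h^{-1}\cdot y)}\,v_{\ell(h^{-1}\cdot y)}^*=v_h.
\end{equation}
For $h,h'\in\Lambda$, multiplication by $h$ sends the pair $\big(h^{-1}\cdot y,\ s_{h^{-1}h'}(h^{-1}\cdot y)\big)$ to the pair $(s_h(y),s_{h'}(y))$. So Lemma \ref{kernel} ii) gives
\begin{equation}\label{pos}
F_{h^{-1}h'}(h^{-1}\cdot y)=W(h^{-1}\cdot y)\,k(s_h(y),s_{h'}(y))\,W(h'^{-1}\cdot y)^*.
\end{equation}
For fixed $y$, all the points $s_h(y)$ lie in one $\Gamma$-orbit. Hence \eqref{pos} is a positive definite kernel in $(h,h')$.

Let $\eta_n\in L_2(Y)$ be almost invariant unit vectors. Replacing $\eta_n$ by $|\eta_n|$, we may assume $\eta_n\ge0$. Consider the Bochner integrals
\[\psi_n(h)=\int_Y\eta_n(y)\,\eta_n(h^{-1}\cdot y)\,F_h(y)\,dm(y)\in B.\]
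Then $\psi_n(e)=1$. Since the measure is invariant,
\[\psi_n(h^{-1}h')=\int_Y\eta_n(h^{-1}\cdot y)\,\eta_n(h'^{-1}\cdot y)\,F_{h^{-1}h'}(h^{-1}\cdot y)\,dm(y).\]
By \eqref{pos}, $\psi_n$ is positive definite, so it defines a ucp map $\psi_n:A\to B$. By \eqref{lifts},
\[q(\psi_n(v_h))=\Big(\int_Y\eta_n(y)\eta_n(h^{-1}\cdot y)\,dm(y)\Big)v_h\longrightarrow v_h.\]
Thus the liftable ucp maps $q\circ\psi_n$ converge pointwise to $\id_A$. By Theorem \ref{known} ii), there is a ucp map $\psi:A\to B$ with $q\circ\psi=\id_A$. When $m(Y)<\infty$, a constant $\eta_n$ gives such a section directly.

Finally, let $\phi:A\to B'/J'$ be any ucp map. By Theorem \ref{known} i), $\phi\circ q$ has a ucp lift $\theta:B\to B'$. Then $\theta\circ\psi$ is a ucp lift of $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{twist}, $C^*(\Gamma)$ has the LP. Choose a coupling with $m(Y)<\infty$. The constant function is an invariant vector in $L_2(Y)$, so Theorem \ref{coupling} shows that $C^*(\Lambda)$ has the LP. A second application of Theorem \ref{twist} gives the LP for $C^*(\Lambda,\si')$.
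\end{proof}

\begin{rem}{\rm
Theorem \ref{coupling} contains the two permanence properties of the LP recalled in the Introduction. For a subgroup $\Lambda\subset\Gamma$, take $\Omega=\Gamma$. For a normal subgroup $\Gamma\subset\Lambda$ with amenable quotient, take $\Omega=\Lambda$, so that $L_2(Y)=\ell_2(\Lambda/\Gamma)$. We make no claim that the LLP is a measure equivalence invariant.}
\end{rem}

\begin{cor}
The following hold for every choice of the cocycle $\si$.
\begin{enumerate}
\item[i)] If $\Gamma$ is a treeable countable group, then $C^*(\Gamma,\si)$ has the LP.
\item[ii)] Let $G$ be a locally compact second countable group. Either $C^*(\Gamma,\si)$ has the LP for all lattices $\Gamma\subset G$, or it has the LP for none.
\item[iii)] Let $T_1,T_2$ be regular trees of finite degree at least $3$. If $\Gamma$ is a lattice in $\operatorname{Aut}(T_1)\times\operatorname{Aut}(T_2)$, then $C^*(\Gamma,\si)$ does not have the LP.
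\end{enumerate}
\end{cor}
\begin{proof}
A treeable group is measure equivalent to a countable free group, possibly trivial or cyclic \cite{Hj}. This gives i). Two lattices in $G$ are coupled by left and right translation on $G$, which gives ii). The group in iii) contains a lattice $\F_k\times\F_l$ with $k,l\ge2$, whose full $C^*$-algebra fails the LP by \cite{Io26,Ro26}. So iii) follows from ii).
\end{proof}

\section{The lifting problem for wreath products}
We first treat wreath products by $\F_2$. In a representation of $(\Z/2)\wr\F_2$ all lamps commute, so they can be measured together. The following lemma assigns to such a measurement a density matrix that does not depend on how the outcomes are labelled.

We use the Powers--St{\o}rmer inequalities for positive matrices (see \cite[Proposition 6.2.4]{BO}),
\begin{equation}\label{PS}
\|x-y\|_2^2\le\|x^2-y^2\|_1\le\|x-y\|_2\,\|x+y\|_2.
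\end{equation}
Let $S$ be a compact metrizable space and $\pi:C(S)\to B(K)$ a unital representation. Let $H$ be a finite dimensional Hilbert space, $\tr$ the normalized trace on $B(H)$, and $L=L_2(B(H),\tr)$. For an isometry $V:H\to K$, the Riesz and Radon--Nikodym theorems give a finite measure $\mu$ on $S$ and a Borel function $a:S\to B(H)_+$ with
\[V^*\pi(b)V=\int_Sb\,a^2\,d\mu,\qquad b\in C(S).\]
Then $a$ is a unit vector in $L_2(\mu;L)$. Hence
\[\rho_V=\int_S|a(s)\rangle\langle a(s)|\,d\mu(s)\]
is a positive operator on $L$ with $\Tr\rho_V=1$. Passing to a dominating measure multiplies $a$ by the square root of a density, so $\rho_V$ does not depend on $\mu$. For a unitary $u\in B(H)$, let $\Ad u$ be the unitary $x\mapsto uxu^*$ of $L$.

\begin{lemma}\label{density}
Let $V,V':H\to K$ be isometries.
\begin{enumerate}
\item[i)] Suppose $w$ is a unitary on $K$ and $\beta$ is a homeomorphism of $S$ such that $w^*\pi(b)w=\pi(b\circ\beta)$ for all $b$. Then $\rho_{wV}=\rho_V$.
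\item[ii)] $\|\rho_V-\rho_{V'}\|_1\le(8\|V-V'\|)^{1/2}$.
\item[iii)] Let $\chi\in C(S)$ and $p,u\in B(H)$ be unitaries. Suppose that $\|\pi(\chi)V-Vp\|\le\eps$ and that $pu=\zeta up$ for a scalar $\zeta\ne1$. Then
\[|\Tr(\rho_V\Ad p)-1|\le2\eps,\qquad|\Tr(\rho_V\Ad u)|\le\frac{2\eps}{|1-\zeta|}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
For i), the isometry $wV$ is represented by the measure $\beta_*\mu$ and the function $a\circ\beta^{-1}$.

For ii), represent $V$ and $V'$ by $a$ and $a'$ with a common measure $\mu$. The algebra $C(S)\ten B(H)^{op}$ acts on the operators $T:H\to K$, with the normalized Hilbert--Schmidt norm, by $(b\ten x)T=\pi(b)Tx$. The vector state of $V$ is
\[b\ten x\mapsto\int_Sb\,\tr(a^2x)\,d\mu,\]
and similarly for $V'$. The difference of the two states has norm $\int\tr|a^2-a'^2|\,d\mu$. This norm is at most $2\|V-V'\|$. By \eqref{PS} we get $\|a-a'\|^2\le2\|V-V'\|$, the norm on the left being that of $L_2(\mu;L)$. The Cauchy--Schwarz inequality gives $\|\rho_V-\rho_{V'}\|_1\le2\|a-a'\|$, and ii) follows.

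For iii), we compute in $L_2(\mu;L)$:
\[\|pa-\chi a\|^2=2-2\operatorname{Re}\tr\big(V^*\pi(\chi)^*Vp\big)\le\|\pi(\chi)V-Vp\|^2\le\eps^2.\]
Since $a(s)$ is self-adjoint and $p-\chi(s)$ is normal, also $\|ap-\chi a\|\le\eps$. Thus $\|pap^*-a\|\le2\eps$. The first estimate follows because $\Tr(\rho_V\Ad p)=\langle pap^*,a\rangle$.

Now put $d=uau^*$. Then $pd=\zeta\,u(pa)u^*$, so $\|pd-\zeta\chi d\|\le\eps$. Therefore $\langle d,a\rangle=\langle pd,pa\rangle$ is within $2\eps$ of $\langle\zeta\chi d,\chi a\rangle=\zeta\langle d,a\rangle$. As $\Tr(\rho_V\Ad u)=\langle d,a\rangle$, this is the second estimate.
\end{proof}

\begin{prop}\label{lamp}
If $\Sigma$ is a nontrivial cyclic group, then $C^*(\Sigma\wr\F_2)$ does not have the LLP.
\end{prop}
\begin{proof}
Let $s_1,s_2$ be free generators of $\F_2$, and let $t$ generate the copy of $\Sigma$ at the identity. Put $r=|\Sigma|$ if $\Sigma$ is finite and $r=2$ otherwise, and let $\zeta=e^{2\pi i/r}$. The group $\Sigma\wr\F_2$ is presented by the relations
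\[[t,gtg^{-1}]=1,\qquad g\in\F_2,\]
together with $t^r=1$ when $\Sigma$ is finite.

Take a sequence of $4$-regular expander graphs (see \cite{HLW}), viewed as Schreier graphs of $\F_2$. This gives finite $\F_2$-sets $Y_n$ with $|Y_n|\to\infty$ and a constant $\kappa$ such that
\begin{equation}\label{poincare}
\frac1{|Y_n|^2}\sum_{y,y'\in Y_n}\|\xi_y-\xi_{y'}\|^2\le\kappa\max_{y,j}\|\xi_{s_jy}-\xi_y\|^2
\end{equation}
for every function $\xi$ from $Y_n$ to a Hilbert space. Choose integers $R_n\to\infty$ with $5^{R_n}\le|Y_n|/2$. Call two points of $Y_n$ \emph{far} if their distance exceeds $R_n$. At least half of all ordered pairs are far.

We build the lamps by the tensor construction of \cite{Gao}. Fix unitaries $u,v$ on $\C^r$ with $u^r=v^r=1$ and $uv=\zeta vu$. Let $H_n$ be a tensor product of copies of $\C^r$, one for each unordered far pair. In the factor belonging to a pair, assign $u$ to one of its two points and $v$ to the other. For $y\in Y_n$, let $p_y$ be the tensor product of the unitaries assigned to $y$, with the identity in all remaining factors. Then $p_y^r=1$, and
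\[p_yp_{y'}=\zeta^{\pm1}p_{y'}p_y\ \text{ if $y,y'$ are far},\qquad p_yp_{y'}=p_{y'}p_y\ \text{ otherwise}.\]
On $\ell_2(Y_n)\ten H_n$, let $U_n$ be the permutation representation of $\F_2$ and set
\[P_n=\sum_{y\in Y_n}e_{yy}\ten p_y.\]
Then $P_n^r=1$, and $P_n$ commutes with $U_n(g)P_nU_n(g)^*$ whenever $|g|\le R_n$. So $s_j\mapsto(U_n(s_j))_n$ and $t\mapsto(P_n)_n$ define a $*$-homomorphism
\[C^*(\Sigma\wr\F_2)\to\prod_nB(\ell_2(Y_n)\ten H_n)\Big/\bigoplus_nB(\ell_2(Y_n)\ten H_n).\]

Suppose the LLP holds. Lift this map on the operator system spanned by $1$, the generators and their inverses. Extend each coordinate by Arveson's extension theorem, and write the resulting ucp map as $\Phi_n=W^*\pi(\cdot)W$ by Stinespring's theorem. For unitaries $x$ and $U$ we have
\[\|\pi(x)W-WU\|^2\le2\|\Phi_n(x)-U\|.\]
Hence, given $\eps>0$, for large $n$ the isometries $W_y=W(\delta_y\ten\,\cdot\,)$ on $H_n$ satisfy
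\begin{equation}\label{almost}
\|\pi(s_j)W_y-W_{s_jy}\|\le\eps,\qquad\|\pi(t)W_y-W_yp_y\|\le\eps.
\end{equation}

Write $C^*(\bigoplus_{\F_2}\Sigma)=C(S)$ and $\rho_y=\rho_{W_y}$. Conjugation by $s_j$ acts on $C(S)$ by a homeomorphism of $S$. So Lemma \ref{density} i) and ii), together with \eqref{PS} and \eqref{almost}, give
\begin{equation}\label{near}
\|\rho_{s_jy}^{1/2}-\rho_y^{1/2}\|_2^2\le\|\rho_{s_jy}-\rho_y\|_1\le(8\eps)^{1/2}.
\end{equation}
If $y$ and $y'$ are far, Lemma \ref{density} iii) gives
\[\|\rho_{y'}-\rho_y\|_1\ge\big|\Tr\big((\rho_{y'}-\rho_y)\Ad p_{y'}\big)\big|\ge1-2\eps-\frac{2\eps}{|1-\zeta|}.\]
For small $\eps$ this is at least $1/2$, and then $\|\rho_{y'}^{1/2}-\rho_y^{1/2}\|_2\ge1/4$ by \eqref{PS}. Apply \eqref{poincare} to $\xi_y=\rho_y^{1/2}$ and use \eqref{near}. We obtain $1/32\le\kappa(8\eps)^{1/2}$, which is false for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wreath}]
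Let $\Sigma_0\subset\Sigma$ be a nontrivial cyclic subgroup, and put $\Lambda=\Sigma_0\wr\F_2$ and $G=\Sigma\wr\Gamma$. If $\Gamma$ contains $\F_2$, then $G$ contains $\Lambda$. In that case $C^*(G)$ fails the LLP by Proposition \ref{lamp}, since the LLP passes to subgroups.

For general $\Gamma$, Theorem \ref{main} and Proposition \ref{lamp} reduce us to showing that $\Lambda$ is a measure equivalence subgroup of $G$. By the theorem of Gaboriau and Lyons \cite{GL}, there is a standard probability space $(Z,\nu)$ with free measure preserving actions of $\Gamma$ and $\F_2$ such that $\F_2z\subset\Gamma z$ for almost all $z$. After removing a null set, define $c(s,z)\in\Gamma$ by $sz=c(s,z)z$. Then
\[c(ss',z)=c(s,s'z)c(s',z),\]
and $c(\cdot,z)$ is injective for every $z$.

Let $\iota_z:\bigoplus_{\F_2}\Sigma_0\to\bigoplus_\Gamma\Sigma$ be the injective homomorphism that moves the lamp at $s$ to the position $c(s^{-1},z)^{-1}$. The cocycle identity gives
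\[c(s,z)\,\iota_z(a)\,c(s,z)^{-1}=\iota_{sz}(sas^{-1}).\]
Let $\Lambda$ act on $Z$ through $\F_2$. It follows that
\[\tilde c(as,z)=\iota_{sz}(a)\,c(s,z),\qquad a\in\textstyle\bigoplus_{\F_2}\Sigma_0,\ s\in\F_2,\]
is a cocycle $\Lambda\times Z\to G$, and $\tilde c(\cdot,z)$ is injective for every $z$.

Give $\Omega=Z\times G$ the product of $\nu$ and counting measure. Let $G$ act by right translation in the second coordinate, and let $\Lambda$ act by $h(z,g)=(hz,\tilde c(h,z)g)$. These actions are free and measure preserving, and they commute. The set $Z\times\{e\}$ is a fundamental domain for $G$ of measure one. The second coordinate is injective on every $\Lambda$-orbit. Enumerating $G$ and choosing in each orbit the point with the least second coordinate, we get a Borel fundamental domain for $\Lambda$. So $\Omega$ is the required coupling.
\end{proof}

\section{Appendix: Positive definite functions and lifting theorems}
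We recall the twisted form of Naimark's dilation theorem, with its short proof.
\begin{lemma}\label{naimark}
Let $B$ be a unital $C^*$-algebra. The formula $f(g)=\phi(u_g)$ is a bijection between ucp maps $\phi:C^*(\Gamma,\si)\to B$ and $\si$-positive definite functions $f:\Gamma\to B$ with $f(e)=1$.
\end{lemma}
\begin{proof}
A ucp map gives such a function by \eqref{star}. Conversely, let $f$ be given, and represent $B$ faithfully on $H$. The Kolmogorov decomposition gives operators $V_g:H\to K$, whose ranges span a dense subspace, with
\[V_g^*V_h=\overline{\si(g,g^{-1}h)}f(g^{-1}h).\]
By the cocycle identity, $\pi(s)V_g=\si(s,g)V_{sg}$ defines a $\si$-representation on $K$. The operator $V_e$ is an isometry and $V_e^*\pi(g)V_e=f(g)$. Hence $V_e^*\pi(\cdot)V_e$ is a ucp map on $C^*(\Gamma,\si)$, and by density its range lies in $B$.
\end{proof}

A $C^*$-algebra is QWEP if it is a quotient of a $C^*$-algebra with the weak expectation property. A tracial von Neumann algebra $N$ is Connes embeddable if it embeds, preserving the trace, into an ultrapower of the hyperfinite II$_1$ factor. In that case $N$ and $B(\ell_2)\bar\ten N$ are QWEP (see \cite{Ki93,Oz04}). The published results on lifting that we use are collected below.
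\begin{theorem}\label{known}
Let $A$ be a separable unital $C^*$-algebra, and let $J$ be a closed ideal in a unital $C^*$-algebra $B$.
\begin{enumerate}
\item[i)] {\rm(Kirchberg \cite[Lemma 3.3]{Ki94})} The full $C^*$-algebra of a countable free group has the LP.
\item[ii)] {\rm(Arveson \cite[Theorem 6]{Ar})} The set of ucp maps $A\to B/J$ that have a ucp lift is closed under pointwise norm limits.
\item[iii)] {\rm(Kirchberg \cite{Ki93}; see \cite[Corollary 3.12]{Oz04})} If $A$ has the LLP and $B$ is QWEP, then every ucp map $A\to B/J$ has a ucp lift.
\item[iv)] {\rm(Ozawa \cite[Section 3]{Oz04})} $A$ has the LLP if and only if every ucp map from $A$ to the Calkin algebra has a ucp lift to $B(\ell_2)$.
\item[v)] {\rm(Pisier \cite{Pi})} $A$ has the LP if and only if the natural map
\[A\ten_{\max}\prod_iD_i\to\prod_i(A\ten_{\max}D_i)\]
is isometric for every family of $C^*$-algebras $D_i$.
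\end{enumerate}
\end{theorem}

\end{document}
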